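\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Rotating type I blow-up for Keller--Segel]
{Type I blow-up for the Keller--Segel equation need not be self-similar:
rotating and nonradial profiles in high dimensions}
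\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Keller--Segel system, type I blow-up, rotated self-similar
solution, nonradial profile, Lyapunov--Schmidt reduction}

\begin{document}

\begin{abstract}
For the parabolic-elliptic Keller--Segel equation in dimensions $d\ge3$,
every nonnegative radial type~I singularity is asymptotically self-similar.
We prove that this fails without radial symmetry in every sufficiently
large dimension. We construct a smooth positive profile, decaying like
$|y|^{-2}$, that rotates at a nonzero constant speed in similarity
variables. We then find nonnegative compactly supported data whose
solutions blow up at one point, at the type~I rate, and converge to this
periodic orbit. In these dimensions the equation therefore has no
monotonicity formula of Giga--Kohn type. We also construct decaying
self-similar profiles that are not radial.

The large parameter is the dimension. Near a sphere of codimension six the
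profile equation is a perturbation of $\Delta W+W^2=0$ in $\R^6$, and the
Newton field of a bubble is a wake that extends on one side only. The
rotation comes from the resulting non-reciprocal forces in a cluster of
four bubbles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

This article concerns singularities of the Keller--Segel system
\begin{equation}\label{KS}
 u_t=\Delta u-\nabla\cdot(u\nabla\Phi_u),\qquad -\Delta\Phi_u=u,
 \qquad x\in\R^d,\quad d\ge3,
\end{equation}
a model of chemotactic aggregation and of self-gravitating Brownian
particles \cite{KS,BCKSV}. Here $\nabla\Phi_u=\nabla K*u$, where $K$ is
the fundamental solution of $-\Delta$. A singularity at time $T$ is of
\emph{type~I} if $(T-t)\|u(t)\|_{L^\infty}$ stays bounded. The basic
examples are the self-similar solutions $(T-t)^{-1}U(x/\sqrt{T-t})$, whose
profiles solve
\begin{equation}\label{SS}
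 -\Delta U+\tfrac12y\cdot\nabla U+U=U^2-\nabla\Phi_U\cdot\nabla U.
\end{equation}

\emph{Radial solutions.}
Equation \eqref{SS} has an explicit decaying radial solution in every
dimension $d\ge3$, and infinitely many when $3\le d\le9$
\cite{HMV,BCKSV,NWZ}. Giga, Mizoguchi and Senba \cite{GMS} proved that for
a nonnegative radial solution with type~I blow-up, the rescaled density
$(T-t)u(t,\sqrt{T-t}\,y)$ converges locally uniformly to a solution of
\eqref{SS}. Chabi and Souplet \cite{CS} simplified the proof and, for
decreasing solutions, extended the description to the original variables.
The radial stability of the profiles was established by Glogi\'c and
Sch\"orkhuber \cite{GS} and by Collot and Zhang \cite{CZ}.

\emph{Solutions without symmetry.}
In dimension three, Li and Zhou \cite{LZ} proved that the explicit profile
is stable under nonradial perturbations. Li, Sun and Zhang \cite{LSZ}
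treated the profiles of large index from \cite{NWZ}, and found that every
unstable mode not generated by a symmetry is radial. They also point out
that the classification of the profiles is open. These results describe
neighbourhoods of radial profiles and leave two basic questions.
\begin{enumerate}
\item[(Q1)] Is every type~I singularity asymptotically self-similar?
\item[(Q2)] Is every positive solution of \eqref{SS} that decays at
infinity radial?
\end{enumerate}
For the semilinear heat equation, the weighted energy of Giga and Kohn
\cite{GK} forces every rescaled limit of a type~I singularity to be
self-similar. No such functional is known for \eqref{KS}, and the proofs in
\cite{GMS,CS} count intersections of functions of one variable. The same
difficulty arises for the Navier--Stokes equations. There Perelman proposed
to look for solutions that are self-similar up to a uniform rotation; see
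\cite{BT,PV}. We use his ansatz to answer (Q1) negatively in large
dimensions, and we do the same for (Q2).

\subsection{Main results}

Let $Jy=(-y_2,y_1,0,\dots,0)$ and $\Omega\in\R$. With $s=-\log(T-t)$, the
function
\begin{equation}\label{ansatz}
 u(t,x)=\frac1{T-t}\,U\Big(e^{s\Omega J}\frac{x}{\sqrt{T-t}}\Big)
\end{equation}
solves \eqref{KS} if and only if
\begin{equation}\label{RSS}
 \cL U=U^2-\nabla\Phi_U\cdot\nabla U,\qquad
 \cL:=-\Delta+\big(\tfrac12y+\Omega Jy\big)\cdot\nabla+1.
\end{equation}
We call $U$ a \emph{decaying profile with speed $\Omega$} if it is a smooth
solution of \eqref{RSS} on $\R^d$ and, for some $C>0$,
\begin{equation}\label{decay}
 C^{-1}\jb y^{-2}\le U(y)\le C\jb y^{-2},\qquad
 |\nabla U(y)|\le C\jb y^{-5/2}.
\end{equation}

\begin{theorem}[Rotating profiles]\label{thm:rot}
There is $d_0$ such that for every $d\ge d_0$ there exists a decaying
profile $U$ with speed $\Omega_d>0$ and $U\circ e^{\pi J}\ne U$. The speeds
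$\Omega_d$ converge to a positive limit as $d\to\infty$.
\end{theorem}

\begin{theorem}[Nonradial self-similar profiles]\label{thm:stat}
For every $d\ge d_0$ there exists a decaying profile with speed $0$ that is
invariant under $O(5)\times O(d-5)$ and is not radial.
\end{theorem}

These profiles have infinite mass, but they attract solutions of finite
mass. Let $\cB$ be the closure of $C_c^\infty(\R^d)$ in the norm
$\|v\|_\cB=\sup\jb y^{7/4}(|v|+|\nabla v|)$.

\begin{theorem}[Finite-codimensional stability]\label{thm:stab}
Let $U$ be a decaying profile with speed $\Omega$. There are $\beta>0$ and a
local Lipschitz graph $\mathcal M\ni0$ of finite codimension in $\cB$ with
the following property. For $v_0\in\mathcal M$, the datum $U+v_0$ generates
a solution of \eqref{KS} on $[0,1)$ of the form
\begin{equation}\label{stabform}
 u(t,x)=\frac1{1-t}\,(U+v(s))\Big(e^{s\Omega J}\frac x{\sqrt{1-t}}\Big),
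 \qquad \|v(s)\|_\cB\le Ce^{-\beta s},
\end{equation}
where $s=-\log(1-t)$. The set $U+\mathcal M$ contains nonnegative functions
in $C_c^\infty(\R^d)$. Their solutions satisfy
$0\le u(t,x)\le C(1-t+|x|^2)^{-1}$.
\end{theorem}

\begin{corollary}[Type I blow-up without a self-similar limit]\label{cor}
For every $d\ge d_0$ there is $0\le u_0\in C_c^\infty(\R^d)$ whose solution
blows up at time $1$, only at the origin and with type~I rate, while
$(1-t)u(t,\sqrt{1-t}\,\cdot)$ has no limit as $t\to1$. Its limit points in
$L^\infty$ form a nonconstant periodic orbit of the rescaled flow, and none
of them solves \eqref{SS}.
\end{corollary}

\subsection{Comments on the results}

\emph{The role of radial symmetry.}
Corollary~\ref{cor} shows that the theorem of \cite{GMS} is false without
symmetry, even for smooth compactly supported data and single-point
blow-up. The periodic orbit also excludes any functional that decreases
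strictly along all nonstationary rescaled solutions, as the Giga--Kohn
energy does. Theorem~\ref{thm:stat} shows that a classification of the
decaying profiles cannot be reduced to the radial one. To our knowledge,
these are the first backward profiles for \eqref{KS} that are nonradial and
decay in all directions.

\medskip
\noindent\emph{What is not proved.}
The threshold $d_0$ comes from compactness arguments and is not explicit.
Both questions remain open in dimension three. We do not compute the
codimension in Theorem~\ref{thm:stab}, and we expect the new profiles to be
unstable.

\medskip
\noindent\emph{Related constructions.}
The reduction in weighted supremum norms follows a standard scheme for
critical elliptic problems \cite{Rey,DFM}. The closest geometric precedent
is the work of del Pino, Musso, Wei and Zhou \cite{DMWZ}. They obtain
type~II blow-up for a semilinear heat equation by placing a critical bubble
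along a sphere that shrinks at the self-similar rate. The idea of turning a
Laplacian in many auxiliary variables into a first-order derivative appears
in \cite[Section~6]{Per}. That non-reciprocal interactions can sustain
rotation is familiar in physics \cite{FHLV}. Theorem~\ref{thm:stab} is a
stable manifold argument in the spirit of \cite{CZ,LZ2}.

\subsection{Strategy of the proof}

\noindent\textbf{Step 1. A large dimension weakens the drift.}
Write $\R^d=\R^5\times\R^N$ and impose $O(N)$ symmetry. Near the sphere
$\{0\}\times\{|y''|=\sqrt{2N}\}$, the Laplacian contains a normal derivative
with coefficient $\kappa=\sqrt{N/2}$. In $\cL$ this term is cancelled by
$\frac12y\cdot\nabla$. In the Poisson equation it is not cancelled, and it
makes $\nabla\Phi_U$ small. At short scales \eqref{RSS} becomes
$\Delta W+W^2=0$ in $\R^6$, which is the Sobolev-critical equation.

\medskip
\noindent\textbf{Step 2. Bubbles and wakes.}
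We look for $U$ near a sum of critical bubbles. To leading order, the
Newton potential of a bubble is obtained by integrating the bubble in the
normal direction. It is a wake that trails towards the inside of the
sphere. The effect of a bubble's own wake can balance that of the
similarity drift, which gives Theorem~\ref{thm:stat}.

\medskip
\noindent\textbf{Step 3. A cluster that rotates.}
We arrange four bubbles in the shape of an inverted letter Y, with the
central one in the wake of the top one. The wake holds the central bubble
at a definite distance from its axis, and there is no equal reaction on the
top bubble. The positions in the $(y_1,y_2)$-plane then solve an eigenvalue
problem for a nonsymmetric real matrix, with eigenvalue $\frac12+i\Omega$.
An explicit inequality shows that $\Omega\ne0$.

\medskip
\noindent\emph{Organization of the article.}
Section~\ref{sec:unif} contains estimates that are uniform in $d$, and
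Section~\ref{sec:red} reduces \eqref{RSS} to finitely many equations. These
are solved in Section~\ref{sec:con}. Section~\ref{sec:stab} proves
Theorem~\ref{thm:stab} and Corollary~\ref{cor}. Appendix~\ref{app} contains
two explicit computations, both of which can be checked by hand.

\subsection{Notations}

We write $\jb y=(1+|y|^2)^{1/2}$. In Sections~\ref{sec:unif}--\ref{sec:con}
the dimension is large, $o(1)$ refers to $d\to\infty$, and the constants in
$\lesssim$, $\asymp$ and $O(\cdot)$ are independent of $d$ unless we say
that $d$ is fixed. The gradient on $\R^d$ is $\nabla$, and the gradient on
$\R^6$ is $\partial$. The function $\chi$ is a radial cutoff, equal to $1$
on the unit ball and to $0$ outside the ball of radius $2$, with
$0\le\chi\le1$. The \emph{index} of an isolated zero of a continuous map is
its local Brouwer degree.

For $X=(X',X_6)\in\R^5\times\R$, set
\[
 W(X)=24\jb X^{-4},\qquad Z_0=2W+X\cdot\partial W,\qquad
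 Z_a=\partial_aW\quad(1\le a\le6).
\]
Then $\Delta W+W^2=0$. The kernel of $\Delta+2W$ in $\dot H^1(\R^6)$ is
spanned by $Z_0,\dots,Z_6$ \cite{Rey,BE}. The wake of $W$ and its limit far
behind the bubble are
\[
 \Psi(X)=\int_{X_6}^\infty W(X',t)\,dt,\qquad
 F(X')=\int_\R W(X',t)\,dt=12\pi\jb{X'}^{-3}.
\]
They satisfy
\begin{equation}\label{Psi}
 \begin{gathered}
 \Psi(X',X_6)+\Psi(X',-X_6)=F(X'),\\
 |\partial^n\Psi(X)|\lesssim
 \big(1+\operatorname{dist}(X,\{0\}\times(-\infty,0])\big)^{-3-n}.
 \end{gathered}
\end{equation}
For $\tau>0$, $\sigma\in\R$ and $0\le a\le6$, define
\begin{equation}\label{G}
 G_a(\tau,\sigma)=\tau^2\int_{\R^6}
 (\partial F)\big(\tau(X'+\sigma e_1)\big)\cdot\partial W\;Z_a\,dX.
\end{equation}
By parity, $G_a=0$ for $2\le a\le6$. Finally, with norms in $L^2(\R^6)$,
\[
 \begin{gathered}
 c_1=\|Z_1\|^2,\qquad c_2=\|W\|^2,\qquad
 c_3=\tfrac7{12}\|Z_0\|^2+\tfrac16\|W\|^2,\\
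 c_4=\tfrac1{12}\textstyle\int W^4,\qquad c_5=-\tfrac12G_0(1,0).
 \end{gathered}
\]
Lemma~\ref{lem:wake} shows that $c_5>0$.

\section{Estimates uniform in the dimension}\label{sec:unif}

\subsection{Reduced variables and approximate profiles}

Write $d=5+N$ and $y=(y',y'')\in\R^5\times\R^N$, and set
\[
 \kappa=\sqrt{N/2},\qquad q=\frac{|y''|^2}{4\kappa}-\kappa,\qquad
 z=(y',q)\in\R^5\times[-\kappa,\infty).
\]
We identify $O(N)$-invariant functions of $y$ with functions of $z$. Since
$|\nabla q|^2=1+q/\kappa$, $\Delta q=\kappa$ and
$\frac12y\cdot\nabla q=q+\kappa$, we have on such functions
\begin{equation}\label{ops}
 \Delta=\cD+\kappa\partial_q,\qquad
 \cL=-\cD+Mz\cdot\partial+1,\qquad
 \nabla f\cdot\nabla g=\partial f\cdot\partial g+\frac q\kappa f_qg_q.
\end{equation}
Here $\cD=\Delta_z+\frac q\kappa\partial_q^2$ and
$M=\operatorname{diag}(\frac12I_5,1)+\Omega J$.

Given a length $\delta$, put
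\[
 \ep=\frac1{\kappa\delta},\qquad \eta=\frac\ep\delta,\qquad
 D=\delta\ep^{-1/4}.
\]
We use two regimes:
\[
 \begin{array}{lllll}
 \text{one bubble:}&\delta=\kappa^{-1/3},&\ep=\delta^2,&\eta=\delta;&\\
 \text{four bubbles:}&\delta=\kappa^{-3/7},&\ep=\delta^{4/3},
 &\eta=\delta^{1/3},&D=\delta^{2/3}.
 \end{array}
\]
In both, $\delta^2\le\ep$, $\delta\le\eta\to0$ and $\eta/\kappa=\ep^2$. A
\emph{configuration} consists of a speed $\Omega$, scales $\mu_j$ and
centres $\xi_j=(\xi_j',q_j)\in\R^6$, for one or four indices $j$, such that
\[
 |\Omega|\lesssim1,\qquad \mu_j\asymp\delta,\qquad |\xi_j|\lesssim\eta,
 \qquad \ell_{ij}:=|\xi_i-\xi_j|\asymp D\quad(i\ne j).
\]
All estimates are uniform over configurations once the constants in these
relations are fixed. With $X_j=(z-\xi_j)/\mu_j$, define
\[
 V_j=\frac{W(X_j)}{\mu_j^2},\qquad V=\sum_jV_j,\qquad
 Z_{j,a}=\frac{Z_a(X_j)}{\mu_j^2},\qquad
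 \Psi_j=\frac{\Psi(X_j)}{\kappa\mu_j}.
\]
These are smooth functions on $\R^d$, because $q$ is a polynomial in $y$.

We use the weights
\[
 \rho_j=\delta+|z-\xi_j|,\qquad \rho=\min\{1,\min_j\rho_j\},\qquad
 \omega=1+|y'|^2+|q|.
\]
Let $\cX$ and $\cY$ be the Banach spaces of $O(N)$-invariant functions on
$\R^d$, of class $C^1$ and $C^0$ respectively, with norms
\[
 \|\phi\|_\cX=\sup\big(\rho^2\omega^{3/4}|\phi|
 +\rho^3\omega^{5/4}|\nabla\phi|\big),\qquad
 \|f\|_\cY=\sup\rho^4\omega^{5/4}|f|.
\]
For fixed $d$ we have $\omega\asymp\jb y^2$. Thus, for $f\in\cX$, the field
$\nabla\Phi_f=\nabla K*f=K*\nabla f$ is given by absolutely convergent
integrals.

The bubbles obey
\begin{equation}\label{Vj}
 |\partial^nV_j|+|\partial^nZ_{j,a}|\lesssim\delta^2\rho_j^{-4-n},\qquad
 |Z_{j,a}|\lesssim\delta^3\rho_j^{-5}\quad\text{if }a\ge1.
\end{equation}
Since $\omega\lesssim|z|^2$ for $|z|\ge1$, and
$\max(\rho_i,\rho_j)\gtrsim D$ for $i\ne j$, it follows that
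\begin{equation}\label{V}
 \begin{gathered}
 V+\rho|\nabla V|\lesssim\delta^2\rho^{-4}\omega^{-2},\qquad
 \|V\|_\cX\lesssim1,\\
 V_i\,(V_j+|Z_{j,a}|)\lesssim\ep\rho^{-4}\omega^{-2}\quad(i\ne j).
 \end{gathered}
\end{equation}

\subsection{The Newton field}

\begin{lemma}[Smallness of the field and the wake approximation]\label{lem:newton}
For $f\in\cX$ we have
$\|\nabla\Phi_f\|_{L^\infty}\lesssim\eta\|f\|_\cX$. Moreover,
\begin{equation}\label{wakeapprox}
 |\nabla\Phi_{V_j}-\nabla\Psi_j|\lesssim\eta^2\rho_j
 \qquad\text{for }|z|\le2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that a vector field $h$ satisfies $|h(y)|\le g(q)$. Integrating $K$
over $y'$ gives the Newton kernel of $\R^N$. Newton's theorem for radial
densities in $\R^N$ therefore yields
\[
 |K*h|(y)\le\frac1{N-2}\int_0^\infty
 \min\Big\{1,\frac r{|y''|}\Big\}^{N-2}
 g\Big(\frac{r^2}{4\kappa}-\kappa\Big)\,r\,dr.
\]
With $r^2=4\kappa(\kappa+t)$ and $N=2\kappa^2$, this becomes
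\begin{equation}\label{newton}
 |K*h|(y)\le\frac2\kappa\int_{-\kappa}^\infty
 \min\Big\{1,\frac{\kappa+t}{\kappa+q}\Big\}^{\kappa^2-1}g(t)\,dt.
\end{equation}
For $h=\nabla f$ we may take
$g(t)=C\|f\|_\cX(1+|t|)^{-5/4}\big(1+\sum_j(\delta+|t-q_j|)^{-3}\big)$. Its
integral is $O(\delta^{-2}\|f\|_\cX)$. This proves the first assertion,
since $\eta=\kappa^{-1}\delta^{-2}$.

Next, $-\kappa\partial_q\Psi_j=V_j$, so \eqref{ops} gives
$-\Delta\Psi_j=V_j-\cD\Psi_j$. As $\nabla\Psi_j\to0$ at infinity in $\R^d$,
Liouville's theorem gives
$\nabla\Phi_{V_j}-\nabla\Psi_j=K*\nabla\cD\Psi_j$. By \eqref{Psi},
\[
 |\nabla\cD\Psi_j|\le g(q):=\frac C{\kappa\delta^4}
 \Big(1+\frac{|q|}\kappa\Big)^{3/2}
 \Big(1+\frac{(q-q_j)_+}\delta\Big)^{-6}.
\]
For $|q|\le2$, the right side of \eqref{newton} is at most
\[
 \frac2\kappa\int_q^\infty g+\frac4{\kappa^2}\sup g
 \lesssim\frac{\delta+|q-q_j|+\kappa^{-1}}{\kappa^2\delta^4}
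 \lesssim\eta^2\rho_j.\qedhere
\]
\end{proof}

\subsection{The free resolvent}

The operator $1-\cL$ generates the positive semigroup
\begin{equation}\label{mehler}
 P_sf(y)=\big(e^{(1-e^{-s})\Delta}f\big)\big(e^{-s/2}e^{-s\Omega J}y\big).
\end{equation}
For bounded $f$, the function $\cG f=\int_0^\infty e^{-s}P_sf\,ds$ is the
unique bounded solution of $\cL\phi=f$. It lies in $W^{2,p}_{\rm loc}$ for
every $p<\infty$.

\begin{lemma}[Weighted bounds]\label{lem:res}
We have $\|\cG f\|_\cX\lesssim\|f\|_\cY$.
\end{lemma}

\begin{proof}
\emph{Step 1. The weight at infinity.}
Let $\Theta=L+|y'|^4+q^2$ with $L\ge1$. By \eqref{ops},
\[
 (1-\cL)\Theta=28|y'|^2+2(1+q/\kappa)-2|y'|^4-2q^2\ge-2\Theta,\qquad
 |\nabla\Theta|^2\le24\Theta^{3/2}.
\]
Hence, for $k>0$,
\[
 (1-\cL)\Theta^{-k}\le\big(2k+24k(k+1)L^{-1/2}\big)\Theta^{-k}.
\]
Fix $L$, independently of $d$, so that the bracket is at most
$2k+\frac18$ for $k=\frac38$ and $k=\frac54$. Then $\Theta\asymp\omega^2$
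and, by the maximum principle,
\begin{equation}\label{Theta}
 \cL\Theta^{-3/8}\ge\tfrac18\Theta^{-3/8},\qquad
 P_s\Theta^{-5/4}\le e^{21s/8}\Theta^{-5/4}.
\end{equation}
In every dimension, the Cauchy--Schwarz inequality gives
$|\nabla e^{t\Delta}g|\le(2t)^{-1/2}(e^{t\Delta}g^2)^{1/2}$. If
$|g|\le\omega^{-5/4}$, then \eqref{mehler} and \eqref{Theta} imply
\begin{equation}\label{gradfar}
 |\nabla\cG g|\lesssim\omega^{-5/4}\int_0^\infty
 \frac{e^{-3s/2}e^{21s/16}}{\sqrt{1-e^{-s}}}\,ds\lesssim\omega^{-5/4}.
\end{equation}

\emph{Step 2. A barrier.}
Let $v_j=(\delta^2+|z-\xi_j|^2)^{-1}$. Then $-\Delta_zv_j\ge4v_j^2$. On
$|z|\le1$ we also have
\[
 Mz\cdot\partial v_j+v_j\ge-\big(|z-\xi_j|^2+O(\eta)\big)v_j^2,\qquad
 \frac q\kappa\partial_q^2v_j=O(\kappa^{-1})v_j^2.
\]
Thus $\cL v_j\ge2v_j^2$ there. On $1\le|z|\le2$, the function
$\cL(\chi v_j)$ is bounded uniformly in $d$. For a large constant $C$ we
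obtain
\[
 \cL\Big(\chi\sum_jv_j+C\Theta^{-3/8}\Big)\gtrsim\rho^{-4}\omega^{-5/4}.
\]
If $\|f\|_\cY=1$ and $\phi=\cG f$, the positivity of $\cG$ gives
$|\phi|\lesssim\rho^{-2}\omega^{-3/4}$.

\emph{Step 3. The gradient.}
On $|z|\le4$, the operator $\cL$ is uniformly elliptic in six variables,
with coefficients bounded in $C^1$ uniformly in $d$. Interior estimates on
balls of radius $\rho/2$ give $|\nabla\phi|\lesssim\rho^{-3}$ for
$|z|\le3$. It follows that $|\cL((1-\chi)\phi)|\lesssim\omega^{-5/4}$ on
$\R^d$. Estimate \eqref{gradfar} now gives
$|\nabla\phi|\lesssim\omega^{-5/4}$ for $|z|\ge2$.
\end{proof}

\section{Reduction to finitely many equations}\label{sec:red}

For $0\le a\le6$, define
\[
 H_{j,a}=\frac{(\chi Z_a)(X_j)}{\mu_j^4\int\chi Z_a^2},\qquad
 \Pi_{j,a}f=\int_{\R^6}f\,\chi(z)Z_{j,a}\,dz.
\]
By parity and \eqref{Vj},
\begin{equation}\label{Pi}
 \Pi_{j,a}H_{i,b}=\mathbf 1_{i=j,\,a=b}+O(\ep),\qquad
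 \|H_{j,a}\|_\cY\lesssim1,\qquad |\Pi_{j,a}f|\lesssim\|f\|_\cY.
\end{equation}
We abbreviate $\gamma\cdot H=\sum\gamma_{j,a}H_{j,a}$. For $i\ne j$, set
\[
 \alpha_{ij}=\frac{96c_2}{c_1}\,\frac{\mu_i^2\mu_j^2}{\ell_{ij}^6},\qquad
 \cW_{ij}^a=\int_{\R^6}(\partial\Psi_i\cdot\partial V_j)\,Z_{j,a}\,dz.
\]
This section is devoted to the following result.

\begin{proposition}[The reduced equations]\label{prop:red}
For large $d$ and every configuration, there are $\phi\in\cX$ with
$\|\phi\|_\cX\lesssim\ep$ and real numbers $\gamma_{j,a}$ such that
$U=V+\phi$ solves
\begin{equation}\label{proj}
 \cL U-U^2+\nabla\Phi_U\cdot\nabla U=\gamma\cdot H.
\end{equation}
The $\gamma_{j,a}$ depend continuously on the configuration. An element of
$O(5)$ that commutes with $M$ and permutes the $V_j$ leaves $U$ invariant.
Moreover,
\begin{equation}\label{scale}
 \gamma_{j,0}=c_3\mu_j^2
 +48c_2\sum_{i\ne j}\frac{\mu_i^2\mu_j^2}{\ell_{ij}^4}
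 -\frac{c_5}{\kappa\mu_j}+\sum_{i\ne j}\cW_{ij}^0+o(\ep),
\end{equation}
and, for $1\le a\le6$,
\begin{equation}\label{trans}
 \begin{aligned}
 \gamma_{j,a}={}&c_1\mu_j\Big[(M\xi_j)_a
 -\sum_{i\ne j}(\alpha_{ij}+o(1))(\xi_j-\xi_i)_a\Big]\\
 &+\frac{c_4}{\kappa\mu_j}\mathbf 1_{a=6}
 +\sum_{i\ne j}\cW_{ij}^a+O(\ep^{7/4}).
 \end{aligned}
\end{equation}
\end{proposition}

\subsection{The linearized problem}

\begin{lemma}[Uniform invertibility]\label{lem:lin}
For large $d$ and $f\in\cY$, there is a unique pair $(\phi,\gamma)$, with
$\phi\in\cX$, such that
\begin{equation}\label{lin}
 \cL\phi-2V\phi=f+\gamma\cdot H,\qquad
 \int_{\R^6}\phi H_{j,a}\,dz=0\quad\text{for all }j,a.
\end{equation}
It satisfies $\|\phi\|_\cX+|\gamma|\lesssim\|f\|_\cY$ and
\begin{equation}\label{gam}
 \gamma_{j,a}=-\Pi_{j,a}f+O\big(\ep|\log\delta|\,\|f\|_\cY\big).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. The multipliers.}
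Integration by parts gives
\begin{align*}
 \Pi_{j,a}(\cL\phi-2V\phi)
 ={}&-\int\phi\,(\Delta_z+2V_j)(\chi Z_{j,a})
 +\int(Mz\cdot\partial\phi+\phi)\chi Z_{j,a}\\
 &+\frac1\kappa\int\phi_q\,\partial_q(q\chi Z_{j,a})
 -2\sum_{i\ne j}\int V_i\phi\chi Z_{j,a}.
\end{align*}
Recall that $(\Delta_z+2V_j)Z_{j,a}=0$, and that $|z|\lesssim\eta+\rho$ on
the support of $\chi$. By \eqref{Vj} and \eqref{V}, the four terms are
bounded by $C\|\phi\|_\cX$ times
\[
 \delta^2,\qquad \eta\delta+\delta^2|\log\delta|,\qquad \eta/\kappa,\qquad
 \ep|\log\delta|,
\]
respectively. Applying $\Pi_{j,a}$ to \eqref{lin} and using \eqref{Pi}, we
get
\begin{equation}\label{gam0}
 \gamma_{j,a}=-\Pi_{j,a}f
 +O\big(\ep|\gamma|+\ep|\log\delta|\,\|\phi\|_\cX\big).
\end{equation}

\emph{Step 2. The a priori bound.}
Suppose that, along a sequence with $d\to\infty$, there are solutions with
$\|\phi\|_\cX=1$ and $\|f\|_\cY\to0$. Then $\gamma\to0$ by \eqref{gam0}.
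Lemma~\ref{lem:res} and \eqref{V} give
\[
 1\lesssim\|V\phi\|_\cY+o(1)\lesssim\delta^2\sup|\phi|+o(1).
\]
Since $|\phi|\le\rho^{-2}$, there is a point within distance $O(\delta)$ of
some $\xi_j$ at which $\delta^2|\phi|\gtrsim1$. The functions
$\mu_j^2\phi(\xi_j+\mu_jX)$ are locally uniformly Lipschitz. A subsequence
converges locally uniformly to some $\phi_*\ne0$ with
\[
 \Delta\phi_*+2W\phi_*=0,\qquad |\phi_*|\lesssim\jb X^{-2},\qquad
 \int\phi_*\chi Z_a=0\quad(0\le a\le6).
\]
Thus $\phi_*$ is the Newton potential of $2W\phi_*\in L^{3/2}(\R^6)$, and
so $\phi_*\in\dot H^1$. It is a combination of the $Z_a$, and the
orthogonality conditions force $\phi_*=0$. This contradiction proves
$\|\phi\|_\cX\lesssim\|f\|_\cY$. The remaining bounds follow from
\eqref{gam0}.

\emph{Step 3. Existence.}
For fixed $d$, multiplication by $V$ is compact from $\cX$ to $\cY$. The map
\[
 (\phi,\gamma)\longmapsto
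 \Big(\phi-\cG(2V\phi+\gamma\cdot H),\
 \big(\textstyle\int\phi H_{j,a}\big)_{j,a}\Big)
\]
is therefore a compact perturbation of the identity. It is injective by
Step~2, hence invertible.
\end{proof}

\subsection{The error of the approximate profile}

By \eqref{ops}, the error $E=\cL V-V^2+\nabla\Phi_V\cdot\nabla V$ equals
\begin{equation}\label{E}
 E=\sum_i\big(Mz\cdot\partial V_i+V_i+\nabla\Phi_V\cdot\nabla V_i\big)
 -2\sum_{i<l}V_iV_l-\frac q\kappa V_{qq}.
\end{equation}

\begin{lemma}[Size and projections of the error]\label{lem:err}
We have $\|E\|_\cY\lesssim\ep$. The projections $\Pi_{j,a}E$ are given by
the right sides of \eqref{scale} and \eqref{trans}.
\end{lemma}

\begin{proof}
We have $|z|\lesssim\eta+\rho_i$, $\eta\delta=\ep$ and
$|\nabla\Phi_V|\lesssim\eta$. By \eqref{Vj} and \eqref{V}, the two sums in
\eqref{E} are $O(\ep)$ in $\cY$. The last term is $O(\ep^2)$ in $\cY$,
because $\eta/\kappa=\ep^2$. On $|z|\le2$, replacing
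$\nabla\Phi_V\cdot\nabla V$ by $\partial\Phi_V\cdot\partial V$ also costs
$O(\ep^2\rho^{-4})$. By \eqref{Pi}, these two small terms contribute
$O(\ep^2)$ to the projections. In the main terms below we drop the cutoff
$\chi(z)$, at a cost of $O(\delta^4)=O(\ep^2)$.

\emph{Step 1. Terms that do not contain $V_j$.}
These occur only in the four-bubble regime. For distinct indices, scaling
gives
\[
 \int_{\R^6}\rho_i^{-k_1}\rho_j^{-k_2}\rho_l^{-k_3}\,dz
 \lesssim D^{6-k_1-k_2-k_3}
\]
when $0\le k_1,k_2,k_3<6$ and $k_1+k_2+k_3>6$. A term $i\ne j$ of the first
sum in \eqref{E} is $O(\eta\delta^2\rho_i^{-5}+\delta^2\rho_i^{-4})$ on
$|z|\le2$. It contributes
\[
 O(\eta\delta^4D^{-3}+\delta^4D^{-2})=O(\ep^{7/4}).
\]
A product $V_iV_l$ with $i,l\ne j$ contributes
$O(\delta^6D^{-6})=o(\ep)$ if $a=0$, and
$O(\delta^7D^{-7})=O(\ep^{7/4})$ if $a\ge1$.

\emph{Step 2. The similarity drift.}
Write $Mz=M\xi_j+\mu_jMX_j$. Then
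\[
 \int(Mz\cdot\partial V_j+V_j)Z_{j,a}
 =\mu_j\int(M\xi_j\cdot\partial W)Z_a
 +\mu_j^2\int(MX\cdot\partial W+W)Z_a.
\]
For $a\ge1$, parity gives $c_1\mu_j(M\xi_j)_a$. For $a=0$ only the last
integral survives, and in it $M$ may be replaced by
$\frac16\operatorname{tr}M=\frac7{12}$. Since $\int WZ_0=-c_2$, the result
is $\mu_j^2\int(\frac7{12}Z_0-\frac16W)Z_0=c_3\mu_j^2$.

\emph{Step 3. The products $V_iV_j$.}
For $a\ge1$ we have $Z_{j,a}=\mu_j\partial_aV_j$, so
\[
 -2\int V_iV_jZ_{j,a}=\mu_j\int V_j^2\,\partial_aV_i.
\]
By rotation invariance in $\R^6$, the vector $\int V_j^2\,\partial V_i$ is
exactly parallel to $\xi_j-\xi_i$. The region $|z-\xi_j|\ge\ell_{ij}/2$
contributes a relative error $O(\delta^2/D^2)$. In the complementary ball we
use dominated convergence in the variable $X_j$. This gives
\[
 \int V_j^2\,\partial V_i=(1+o(1))\,c_2\mu_j^2\,\partial V_i(\xi_j)
 =-c_1(\alpha_{ij}+o(1))(\xi_j-\xi_i),
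\]
with a scalar $o(1)$. The same splitting gives
\[
 -2\int V_iV_jZ_{j,0}=2c_2\mu_j^2V_i(\xi_j)+o(\ep)
 =48c_2\mu_i^2\mu_j^2\ell_{ij}^{-4}+o(\ep).
\]

\emph{Step 4. The wakes.}
In $\Pi_{j,a}(\partial\Phi_{V_i}\cdot\partial V_j)$ we replace $\Phi_{V_i}$
by $\Psi_i$. By \eqref{wakeapprox}, the cost is at most
\[
 C\eta^2\delta^4\int(D+\rho_j)\rho_j^{-9}\,dz\lesssim\eta^2\delta D
 =\ep^{7/4}.
\]
For $i\ne j$ this leaves $\cW_{ij}^a$. For $i=j$ it leaves
$(\kappa\mu_j)^{-1}\int(\partial\Psi\cdot\partial W)Z_a$. The last integral
vanishes for $1\le a\le5$, and by \eqref{Psi} it equals
$\frac12G_0(1,0)=-c_5$ for $a=0$. For $a=6$, let
$\mathfrak e=\frac12|\partial W|^2-\frac13W^3$. Since $\Delta W=-W^2$,
\begin{equation}\label{div}
 \operatorname{div}(Z_a\partial W)=\partial_a\mathfrak e\quad(a\ge1),\qquad
 \operatorname{div}(Z_0\partial W)=6\mathfrak e+X\cdot\partial\mathfrak e.
\end{equation}
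Using $\partial_6\Psi=-W$ and $\int W|\partial W|^2=\frac12\int W^4$, we
find
\[
 \int(\partial\Psi\cdot\partial W)Z_6=-\int W\mathfrak e=c_4.\qedhere
\]
\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Proposition~\ref{prop:red}]
Equation \eqref{proj} is the first equation of \eqref{lin} with
$f=-E+\cN(\phi)$, where
\[
 \cN(\phi)=\phi^2-\nabla\Phi_V\cdot\nabla\phi
 -\nabla\Phi_\phi\cdot\nabla(V+\phi).
\]
By the definition of the norms and Lemma~\ref{lem:newton},
\[
 \|\phi_1\phi_2\|_\cY\lesssim\|\phi_1\|_\cX\|\phi_2\|_\cX,\qquad
 \|\nabla\Phi_{\phi_1}\cdot\nabla\phi_2\|_\cY
 \lesssim\eta\|\phi_1\|_\cX\|\phi_2\|_\cX.
\]
Hence $\cN$ has Lipschitz constant $O(\ep+\eta)=o(1)$ on a ball
$\|\phi\|_\cX\le C\ep$. For a suitable $C$, Lemmas~\ref{lem:lin} and
\ref{lem:err} and the contraction principle give a unique solution of
\eqref{lin} in this ball. Uniqueness implies the symmetry statement.

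To prove continuity, fix $d$ and take a convergent sequence of
configurations. The corresponding $\phi$ are bounded in $\cX$ and in
$W^{2,p}_{\rm loc}$. Along a subsequence they converge in $C^1_{\rm loc}$,
the fields $\nabla\Phi_\phi$ converge by dominated convergence, and the
multipliers converge. The limit solves the problem for the limiting
configuration and lies in the corresponding ball. Uniqueness identifies it.

Finally, $|\cN(\phi)|\lesssim\ep^2\rho^{-4}+\eta\ep\rho^{-3}$. Therefore
$\Pi_{j,a}\cN(\phi)=O(\ep^2+\eta\ep\delta)=O(\ep^2)$. By \eqref{gam},
\[
 \gamma_{j,a}=\Pi_{j,a}E+O(\ep^2|\log\delta|),
\]
and Lemma~\ref{lem:err} completes the proof.
\end{proof}

\section{Construction of the profiles}\label{sec:con}

\subsection{Positivity and decay}

\begin{lemma}\label{lem:pos}
If all the $\gamma_{j,a}$ vanish, then $U=V+\phi$ is a decaying profile
with speed $\Omega$.
\end{lemma}

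\begin{proof}
Fix $d$. The function $U$ solves \eqref{RSS} and is smooth by elliptic
regularity. Since $U\in\cX$, we have $U=O(\jb y^{-3/2})$ and
$\nabla U=O(\jb y^{-5/2})$. The operator
$\widetilde\cL=\cL+\nabla\Phi_U\cdot\nabla$ has zeroth-order coefficient
$1$, and $\widetilde\cL U=U^2\ge0$. As $U\not\equiv0$ and $U\to0$ at
infinity, the maximum principle gives $U>0$.

Because $\nabla\Phi_U$ is bounded,
\[
 \widetilde\cL\big(|y|^{-2}\mp|y|^{-5/2}\big)
 =\pm\tfrac14|y|^{-5/2}+O(|y|^{-3})\qquad(|y|\to\infty).
\]
On the other hand, $0\le\widetilde\cL U\le C|y|^{-3}$. Comparison with
multiples of these two functions outside a large ball proves
\eqref{decay}.
\end{proof}

\subsection{One bubble}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
In the one-bubble regime, take $\Omega=0$, $\mu_1=m\delta$ and
$\xi_1=(0,\eta\bar q)$. Then $U$ is $O(5)$-invariant, so $\gamma_{1,a}=0$
for $1\le a\le5$. By \eqref{scale} and \eqref{trans},
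\[
 \ep^{-1}(\gamma_{1,0},\gamma_{1,6})\longrightarrow
 \Big(c_3m^2-\frac{c_5}m,\ c_1m\bar q+\frac{c_4}m\Big),
\]
locally uniformly in $(m,\bar q)\in(0,\infty)\times\R$. Since $c_5>0$, the
limit has a nondegenerate zero. By degree theory, $\gamma$ vanishes at a
nearby point for all large $d$, and Lemma~\ref{lem:pos} applies.

We have $U\asymp\delta^{-2}$ at $z=\xi_1$, whereas $U\lesssim\ep$ on the
subspace $\{y''=0\}$. This subspace meets every sphere centred at the
origin. Hence $U$ is not radial.
\end{proof}

\subsection{Four bubbles}

\begin{proof}[Proof of Theorem~\ref{thm:rot}]
\emph{Step 1. The configuration.}
We work in the four-bubble regime and write points of $\R^6$ as
$(y_1+iy_2,y_3,y_4,y_5,q)$. The unknowns are
\[
 m_1,m_2,m_3,\sigma,b,h,r>0,\qquad \bar q,\Omega\in\R,\qquad
 p,w\in\mathbb C.
\]
These are thirteen real parameters, and they range over a fixed compact
set. Put $m_4=m_3$, $\mu_j=m_j\delta$, $v=m_2\sigma$, $\tau=m_2/m_1$, and
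\begin{align*}
 \xi_1&=\big(\delta p,\ 0,\ 0,\ 0,\ \eta\bar q+Dr(b+h)\big),\\
 \xi_2&=\big(\delta(p+v),\ 0,\ 0,\ 0,\ \eta\bar q+Drb\big),\\
 \xi_{3},\xi_4&=\big(\delta(p+w),\ \pm Dr,\ 0,\ 0,\ \eta\bar q\big).
\end{align*}
Since $\delta\ll D\ll\eta$, this is a configuration. Moreover,
$(Dr/\ell_{ij})^4\to e_{ij}=e_{ji}$, where
\begin{equation}\label{eij}
 \begin{gathered}
 e_{12}=h^{-4},\qquad e_{23}=e_{24}=(1+b^2)^{-2},\\
 e_{13}=e_{14}=(1+(b+h)^2)^{-2},\qquad e_{34}=\tfrac1{16}.
 \end{gathered}
\end{equation}
As $D^6=\delta^4$, the coefficients $\alpha_{ij}$ converge. From now on
$\alpha_{ij}$ denotes the limit
\[
 \alpha_{ij}=96c_2c_1^{-1}\,m_i^2m_j^2\,r^{-6}e_{ij}^{3/2}.
\]

The reflections in $y_3$, $y_4$ and $y_5$ commute with $M$ and permute the
bubbles. It therefore suffices to make thirteen multipliers vanish:
$\gamma_{3,3}$, and $\gamma_{j,a}$ for $j\in\{1,2,3\}$ and
$a\in\{0,1,2,6\}$.

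\emph{Step 2. Only one mutual wake matters.}
If $i\ne j$ and $(i,j)\ne(1,2)$, then $\xi_j$ is at distance at least $cD$
from the half-line $\xi_i-[0,\infty)e_6$. By \eqref{Psi}, we have
$|\partial\Psi_i|\lesssim\eta\ep$ on the ball $|z-\xi_j|\le cD/2$, and
$|\partial\Psi_i|\lesssim\eta$ everywhere. Hence
\[
 |\cW_{ij}^a|\lesssim\eta\ep\delta+\eta\delta^4D^{-3}\lesssim\ep^{7/4}.
\]
For $(i,j)=(1,2)$, write $\Psi(X)=F(X')-\Psi(X',-X_6)$. The second term is a
wake pointing away from $\xi_2$, so the same bound applies to it. The first
term gives \eqref{G}. Thus
\[
 \cW_{12}^a=\frac{\ep}{m_2}\,G_a(\tau,\sigma)+O(\ep^{7/4}),
\]
and the main term vanishes unless $a\in\{0,1\}$.

\emph{Step 3. The limiting system.}
We normalize the multipliers as follows:
\begin{itemize}
\item $\gamma_{j,6}$, $\gamma_{2,1}$ and $\gamma_{j,0}$ are divided by $\ep$;
\item $\gamma_{3,3}$ is divided by $\delta D=\ep^{5/4}$;
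\item $\gamma_{1,1}+i\gamma_{1,2}$, $\gamma_{3,1}+i\gamma_{3,2}$ and
$\gamma_{2,2}$ are divided by $\delta^2=\ep^{3/2}$.
\end{itemize}
The error $O(\ep^{7/4})$ is negligible in every case. By \eqref{scale},
\eqref{trans} and Step~2, the normalized multipliers converge uniformly.
Let $\lambda=\frac12+i\Omega$. Up to positive factors, and in the order just
listed, the limiting equations are
\begin{align}
 c_1m_j^2\bar q+c_4&=0\qquad(j=1,2,3),\label{Lq}\\
 G_1(\tau,\sigma)&=0,\label{Lring}\\
 48c_2r^{-4}m_j^3\sum_{i\ne j}m_i^2e_{ij}
 &=c_5-\mathbf 1_{j=2}\,G_0(\tau,\sigma)\qquad(j=1,2,3),\label{Ls}\\
 \tfrac12-\alpha_{13}-\alpha_{23}-2\alpha_{34}&=0,\label{Lr}\\
 \lambda p+\alpha_{12}v+2\alpha_{13}w&=0,\label{L1}\\
 \lambda(p+w)-\alpha_{13}w-\alpha_{23}(w-v)&=0,\label{L3}\\
 \operatorname{Im}\big[\lambda(p+v)-\alpha_{12}v-2\alpha_{23}(v-w)\big]
 &=0.\label{L2}
\end{align}

\emph{Step 4. A zero of nonzero index.}
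We use three operations that change an index at most by its sign:
diffeomorphic changes of the unknowns, invertible linear combinations of
the equations with continuous coefficients, and the replacement of an
equation $A=B$ between positive quantities by $\log(A/B)=0$. They put the
system in triangular form, meaning that each block of equations involves
only its own unknowns and those of earlier blocks. The index of a
triangular system is the product of the indices of its blocks. This follows
from the homotopy that moves the earlier unknowns in each block to their
values at the zero. The blocks are as follows.

\begin{enumerate}
\item[(a)] \emph{The ratios $m_1/m_2$ and $m_3/m_2$.}
Since $c_4\ne0$, eliminating $\bar q$ from \eqref{Lq} gives
$(m_2/m_1)^2=(m_2/m_3)^2=1$. This zero is nondegenerate.

\item[(b)] \emph{The offset $\sigma$.}
Now $\tau=1$. By Lemma~\ref{lem:wake}, equation \eqref{Lring} has a zero
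$\sigma_*>0$ of index $\pm1$, and
$S:=-G_0(1,\sigma_*)/c_5$ lies in $(1.1,1.3)$.

\item[(c)] \emph{The shape $(b,h)$.}
Two quotients of the equations \eqref{Ls} give
\begin{equation}\label{shape}
 e_{12}+2e_{13}=e_{13}+e_{23}+e_{34},\qquad
 e_{12}+2e_{23}=(1+S)(e_{12}+2e_{13}).
\end{equation}
Lemma~\ref{lem:shape} provides a zero of index $\pm1$.

\item[(d)] \emph{The sizes $(m_2,r)$.}
Equation \eqref{Ls} for $j=1$ and equation \eqref{Lr} prescribe positive
values for $m_2^5r^{-4}$ and $m_2^4r^{-6}$. The solution is unique and
nondegenerate.

\item[(e)] \emph{The height $\bar q$.}
Equation \eqref{Lq} for $j=2$ is linear in $\bar q$.

\item[(f)] \emph{The pair $(w,\Omega)$.}
Subtract \eqref{L1} from \eqref{L3}, and its imaginary part from
\eqref{L2}. By \eqref{Lr}, we have
$\frac12-3\alpha_{13}-\alpha_{23}=\nu$, where
$\nu=2(\alpha_{34}-\alpha_{13})$. The two equations become
\[
 (\nu+i\Omega)w=(\alpha_{12}-\alpha_{23})v,\qquad
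 \Omega v+2(\alpha_{23}-\alpha_{13})\operatorname{Im}w=0.
\]
For $\Omega>0$ the first determines $w$, and the second becomes
\[
 \Omega v\Big(1-\frac{2(\alpha_{23}-\alpha_{13})(\alpha_{12}-\alpha_{23})}
 {\nu^2+\Omega^2}\Big)=0.
\]
The $m_j$ are equal, so the $\alpha_{ij}$ are a common multiple of the
$e_{ij}^{3/2}$. Inequality \eqref{disc} in Lemma~\ref{lem:shape} therefore
says that
\[
 \Omega_*^2:=2(\alpha_{23}-\alpha_{13})(\alpha_{12}-\alpha_{23})-\nu^2>0.
\]
Thus $\Omega=\Omega_*>0$ is a simple zero.

\item[(g)] \emph{The position $p$.}
Equation \eqref{L1} is linear in $p$, and $\lambda\ne0$.
\end{enumerate}
The limiting system thus has an isolated zero of index $\pm1$, at which
$\Omega=\Omega_*>0$.

\emph{Step 5. Conclusion.}
By uniform convergence and the continuity of $\gamma$, for every large $d$
all the multipliers vanish at some point. These points can be chosen to
converge to the zero found in Step~4. Lemma~\ref{lem:pos} gives a decaying
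profile with speed $\Omega_d\to\Omega_*$.

Since $v\gtrsim1$, one of $|p|$ and $|p+v|$ is bounded below. The rotation
$e^{\pi J}$ therefore moves one of the centres $\xi_j$, $j\in\{1,2\}$, by a
distance comparable to $\delta$. It follows that
$V_j(\xi_j)-V_j(e^{\pi J}\xi_j)\gtrsim\delta^{-2}$. At these two points,
$\phi$ and the other bubbles are $O(\ep\delta^{-2})$. Hence
$U\circ e^{\pi J}\ne U$.
\end{proof}

\section{Nonlinear stability}\label{sec:stab}

In this section $d$ and $U$ are fixed, and no symmetry is imposed. Let
$\cC_k$ be the space of continuous functions with
$\sup\jb y^k|f|<\infty$.

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
\emph{Step 1. The time-one map.}
The function \eqref{stabform} solves \eqref{KS} if and only if
$\partial_sv+\cL v=\mathcal Kv+\mathcal Q(v)$, where
\[
 \mathcal Kv=2Uv-\nabla\Phi_U\cdot\nabla v-\nabla\Phi_v\cdot\nabla U,
 \qquad \mathcal Q(v)=v^2-\nabla\Phi_v\cdot\nabla v.
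\]
We have $|\nabla\Phi_U|\lesssim\jb y^{-1}$ and
$|\nabla\Phi_v|\lesssim\|v\|_\cB\jb y^{-3/4}$. By \eqref{decay}, the maps
$\mathcal K$ and $\mathcal Q$ are bounded from $\cB$ to $\cC_{5/2}$. The
first is linear and the second is quadratic.

Let $\mathcal S(s)=e^{-s}P_s$. For $0\le t\le1$ and $k\ge0$ we have
$e^{t\Delta}\jb\cdot^{-k}\lesssim\jb\cdot^{-k}$. Formula \eqref{mehler}
therefore gives
\begin{equation}\label{S}
 \|\mathcal S(s)\|_{\cC_2\to\cC_2}\lesssim1,\qquad
 \|\mathcal S(s)\|_{\cB\to\cB}\lesssim e^{-s/8}\qquad(s\ge0),
\end{equation}
and $\|\mathcal S(s)\|_{\cC_{5/2}\to\cB}\lesssim s^{-1/2}$ for $0<s\le1$.
The last operator is compact, by local smoothing and the gain in decay.

The Duhamel equation is thus solvable on $[0,1]$ for small data, and it
defines a smooth time-one map $\mathcal T$ near $0\in\cB$. The derivative
$A=D\mathcal T(0)$ differs from $\mathcal S(1)$ by a norm-convergent
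integral of compact operators. By \eqref{S}, its essential spectral radius
is at most $e^{-1/8}$.

\emph{Step 2. The stable graph.}
Choose $\beta\in(0,\frac18)$ so that $A$ has no spectrum on the circle of
radius $e^{-\beta}$. Let $\Pi^{\rm s}$ and $\Pi^{\rm u}$ be the Riesz
projections for the spectrum inside and outside this circle. The second has
finite rank. Put $\mathcal R=\mathcal T-A$. For small
$f\in\operatorname{Ran}\Pi^{\rm s}$, the Lyapunov--Perron equation
\[
 v_n=A^nf+\sum_{j<n}A^{n-1-j}\Pi^{\rm s}\mathcal R(v_j)
 -\sum_{j\ge n}A^{n-1-j}\Pi^{\rm u}\mathcal R(v_j)
\]
is a contraction on a small ball for the norm
$\sup_ne^{\beta n}\|v_n\|_\cB$. Its solution is an orbit of $\mathcal T$
with $v_0=f+g(f)$. The map $g$ takes values in
$\operatorname{Ran}\Pi^{\rm u}$ and vanishes at $0$, and its Lipschitz
constant tends to zero as the ball shrinks. The graph $\mathcal M$ of $g$
satisfies \eqref{stabform}.

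\emph{Step 3. Compactly supported data.}
By density, there are $\varphi_1,\dots,\varphi_k\in C_c^\infty$ such that
the $\Pi^{\rm u}\varphi_j$ form a basis of
$\operatorname{Ran}\Pi^{\rm u}$. Consider
\[
 v_0=(\chi(y/R)-1)U+\sum_ja_j\varphi_j.
\]
The first term belongs to $\cB$ and has norm $O(R^{-1/4})$. For large $R$,
the contraction principle gives a solution $a=O(R^{-1/4})$ of
$\Pi^{\rm u}v_0=g(\Pi^{\rm s}v_0)$. Then $v_0\in\mathcal M$, and
\[
 u_0=U+v_0=\chi(y/R)U+\sum_ja_j\varphi_j\in C_c^\infty.
\]
This function is nonnegative for large $R$, because $U$ has a positive
minimum on the supports of the $\varphi_j$.

On every interval $[0,t_0]$ with $t_0<1$, the function $u$ is a bounded
solution of a linear drift--diffusion equation with bounded coefficients.
Hence it is nonnegative and has finite mass. Finally $v_0\in\cC_2$, so
\eqref{S} and Duhamel's formula give
\[
 \|v(s)\|_{\cC_2}\lesssim\|v_0\|_{\cC_2}
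 +\int_0^\infty\|v(s')\|_\cB\,ds'<\infty.
\]
Together with \eqref{decay}, this gives $u\le C(1-t+|x|^2)^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Apply Theorem~\ref{thm:stab} to the profile of Theorem~\ref{thm:rot}. The
upper bound shows that $u$ is of type~I and stays bounded away from the
origin, while $(1-t)u(t,0)\to U(0)>0$. By \eqref{stabform}, the rescaled
solution differs from $U\circ e^{s\Omega_dJ}$ by $o(1)$ in $L^\infty$. Since
$\Omega_d\ne0$, its limit points are exactly the functions
$U\circ e^{\theta J}$, $\theta\in\R$, and these are not all equal. If one of
them solved \eqref{SS}, then $U$ would solve both \eqref{SS} and
\eqref{RSS}. This would give $Jy\cdot\nabla U=0$, which contradicts
$U\circ e^{\pi J}\ne U$.
\end{proof}

\appendix
\section{Auxiliary quantitative bounds}\label{app}

\subsection{A bubble in the wake of an equal bubble}

\begin{lemma}[The equilibrium offset]\label{lem:wake}
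We have $c_5>0$. The function $G_1(1,\cdot)$ has an isolated zero
$\sigma_*>0$ at which it changes sign, and
\[
 1.1<-G_0(1,\sigma_*)/c_5<1.3.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Power series.}
The function $\mathfrak e$ in \eqref{div} satisfies
\begin{align*}
 \mathfrak e&=4608\big(\jb X^{-10}-2\jb X^{-12}\big),\\
 6\mathfrak e+X\cdot\partial\mathfrak e
 &=4608\big(-4\jb X^{-10}+22\jb X^{-12}-24\jb X^{-14}\big).
\end{align*}
Let $T_n(\sigma)=\int_{\R^6}F(X'+\sigma e_1)\jb X^{-2n}\,dX$. Integrating by
parts in \eqref{G}, we obtain
\[
 G_1(1,\sigma)=4608\,\frac d{d\sigma}(T_5-2T_6),\qquad
 -G_0(1,\sigma)=4608\,(-4T_5+22T_6-24T_7).
\]
Put $t=\sigma^2/4$. We integrate in $X_6$, and then combine the two
remaining factors with a Feynman parameter $s$. The result is
\[
 T_n=24\pi^{7/2}\frac{\Gamma(n-\frac32)}{\Gamma(n)}\int_0^1
 s^{1/2}(1-s)^{n-3/2}\big(1+4s(1-s)t\big)^{3/2-n}\,ds.
\]
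For $t<1$, the coefficient of $(-4t)^j$ in $T_n$ is therefore
\[
 24\pi^{7/2}\,\frac{\Gamma(j+\frac32)\Gamma(j+n-\frac32)\Gamma(j+n-\frac12)}
 {\Gamma(n)\,j!\,\Gamma(2j+n+1)}.
\]
By the duplication formula,
$T_5=T_5(0)\sum_j\frac{(3/2)_j(9/2)_j}{(3)_j\,j!}(-t)^j$. The series for
$T_6$ and $T_7$ are obtained by multiplying the $j$th term by
\[
 \frac{(2j+7)(2j+9)}{40(j+3)}\qquad\text{and}\qquad
 \frac{(2j+9)^2(2j+11)}{960(j+3)}.
\]
The corresponding factors for $T_5-2T_6$ and $-4T_5+22T_6-24T_7$ are
\[
 -\frac{4j^2+12j+3}{20(j+3)}\qquad\text{and}\qquad
 \frac{(1-2j)(2j+3)(2j+5)}{40(j+3)}.
\]
Taking $j=0$ gives $c_5=288\,T_5(0)>0$.

Let $\vartheta=t\,d/dt$, and define
\[
 f(t)={}_2F_1(\tfrac52,\tfrac{11}2;5;-t),\qquad
 g(t)={}_2F_1(\tfrac72,\tfrac92;4;-t).
\]
Comparing coefficients, we find, with a constant $c>0$,
\begin{equation}\label{hyp}
 G_1(1,\sigma)=c\,\sigma\big(\vartheta^2+5\vartheta+\tfrac{19}4\big)f,
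 \qquad -G_0(1,\sigma)/c_5=2(1-2\vartheta)g.
\end{equation}
Euler's transformation and Euler's integral
\cite[(15.8.1), (15.6.1)]{DLMF} give
\[
 f=(1+t)^{-3}k_1,\qquad g=(1+t)^{-4}k_2,\qquad
 k_l(t)=\mathbb E\sqrt{1+tB_l}.
\]
Here $B_1,B_2\in[0,1]$ have beta distributions with parameters
$(\frac52,\frac52)$ and $(\frac12,\frac72)$. Their means are $\frac12$ and
$\frac18$.

\emph{Step 2. Location of the zero.}
The hypergeometric equation for $f$ is
\[
 \vartheta(\vartheta+4)f=-t(\vartheta+\tfrac52)(\vartheta+\tfrac{11}2)f.
\]
It implies
\[
 (1+t)\big(\vartheta^2+5\vartheta+\tfrac{19}4\big)f
 =(1-3t)\vartheta f+\big(\tfrac{19}4-9t\big)f.
\]
Since $0\le B_1\le1$ and $\mathbb EB_1=\frac12$, we have
$\frac1{4(1+t)}\le k_1'/k_1\le\frac1{2(1+t)}$. Hence
$\vartheta f/f=-\theta t/(1+t)$ for some $\theta\in[\frac52,\frac{11}4]$,
and $G_1(1,\sigma)$ has the sign of
\[
 \frac{19}4-9t+\theta\,\frac{t(3t-1)}{1+t}.
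\]
At $t=0.6$ this equals $-0.65+0.3\,\theta\ge0.1$. At $t=0.65$ it is at most
$-1.1+0.375\,\theta<0$. By analyticity, $G_1(1,\cdot)$ has an isolated zero
$\sigma_*$ with a change of sign, and $0.6<\sigma_*^2/4<0.65$.

\emph{Step 3. The value of $G_0$.}
By \eqref{hyp},
\[
 -G_0(1,\sigma)/c_5=2(1+t)^{-5}\big[(1+9t)k_2-2t(1+t)k_2'\big].
\]
The function $k_2$ is increasing and concave, with $k_2(0)=1$ and
$k_2'(0)=\frac1{16}$. Thus $1+tk_2'\le k_2\le1+t/16$. For $t\ge\frac17$, the
bracket therefore lies between $1+9t$ and $(1+9t)(1+t/16)$. On
$[0.6,0.65]$ the function $2(1+9t)(1+t)^{-5}$ is decreasing, with values in
$[1.12,1.23]$. Hence
\[
 1.12\le-G_0(1,\sigma_*)/c_5\le1.23\cdot1.05<1.3.\qedhere
\]
\end{proof}

\subsection{The shape of the cluster}

\begin{lemma}[Shape and discriminant]\label{lem:shape}
Let $1.1<S<1.3$, and let $e_{ij}$ be given by \eqref{eij}. System
\eqref{shape} has an isolated solution $(b,h)\in(0,\infty)^2$ of index
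$\pm1$, at which
\begin{equation}\label{disc}
 \big(e_{23}^{3/2}-e_{13}^{3/2}\big)\big(e_{12}^{3/2}-e_{23}^{3/2}\big)
 >2\big(e_{34}^{3/2}-e_{13}^{3/2}\big)^2.
\end{equation}
\end{lemma}

\begin{proof}
The first equation of \eqref{shape} reads $e_{12}+e_{13}=e_{23}+e_{34}$.
For fixed $b>0$, its left side has negative derivative in $h$ and decreases
from $\infty$ to $0$. It therefore defines an analytic function $h=h(b)$.
Along this curve put $Y=16e_{23}$ and $\zeta=16e_{13}$, so that
$16e_{12}=Y+1-\zeta$. The second equation becomes
\[
 R(b):=\frac{3Y+1-\zeta}{Y+1+\zeta}=1+S.
\]

We claim that $\zeta<1$ whenever $b>1/\sqrt3$. Otherwise
$e_{12}\le e_{23}$, so $h\ge\sqrt{1+b^2}$. Then $b+h>\sqrt3$, which gives
$\zeta<1$, a contradiction.

At $b=1/\sqrt3$ we have $h=2/\sqrt3$, $Y=9$ and $\zeta=1$. Hence
$R=27/11>2.3$. At $b=3/2$ we have $Y=256/169$, and $e_{12}>e_{23}$ by the
claim. Thus $h<\sqrt{13}/2$, $(b+h)^2<11$ and $\zeta>1/9$. It follows that
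\[
 R(3/2)<\frac{3Y+8/9}{Y+10/9}<2.1.
\]
The analytic function $R-1-S$ therefore has an isolated zero with a change
of sign in $(1/\sqrt3,3/2)$. This gives a solution of index $\pm1$.

At this solution, $0<\zeta<1$ and $Y>256/169>\sqrt2$. By convexity,
\[
 (Y+1-\zeta)^{3/2}-Y^{3/2}\ge\tfrac32\sqrt Y\,(1-\zeta)
 \ge\sqrt Y\,(1-\zeta^{3/2}).
\]
So \eqref{disc} holds provided that
\[
 \sqrt Y\,(Y^{3/2}-\zeta^{3/2})-2(1-\zeta^{3/2})>0.
\]
The left side is affine in $\zeta^{3/2}\in[0,1]$. Its endpoint values are
$Y^2-2$ and $Y^2-\sqrt Y$, and both are positive.
\end{proof}

\end{document}
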